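\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Mah}{\mathsf{M}}
\newcommand{\norm}[1]{\|#1\|}

\title[Symmetric Galois groups at bounded distance]{Symmetric Galois groups at bounded distance from every polynomial of moderate height}
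\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $C$ such that every monic $A\in\Z[x]$ of degree $n$ with $\norm{A}_1\le\exp(n^{1/100})$ is within $\ell^1$-distance $C$ of a monic polynomial of degree $n$ with Galois group $\Sym(n)$. For these polynomials this answers a question of Tur\'an, with the full Galois group in place of irreducibility. The proof is unconditional, and proceeds by adding a bounded number of random monomials to $A$.
\end{abstract}

\maketitle

\section{Introduction}

An integer polynomial is expected to have the full symmetric Galois group unless there is a reason for it not to. In large degree, theorems of this kind have so far required the whole polynomial to be random. Here we ask how much of the polynomial may be chosen by an adversary.

The extreme form of this question goes back to Tur\'an. He asked in 1962 whether every integer polynomial can be made irreducible, without raising its degree, by changing its coefficients by a bounded total amount (see \cite{Sch67}). Write $\norm{A}_1$ for the sum of the absolute values of the coefficients of $A$. We show that, for monic polynomials of moderate height, a bounded change produces even the largest possible Galois group.

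\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $n\ge1$ and every monic $A\in\Z[x]$ of degree $n$ with $\norm{A}_1\le\exp(n^{1/100})$, there is a monic irreducible $f\in\Z[x]$ of degree $n$ such that
\[
\norm{f-A}_1\le C\qquad\text{and}\qquad\Gal(f)=\Sym(n).
\]
\end{thm}

No Riemann hypothesis is assumed. The theorem applies in particular to all monic polynomials of large degree whose coefficients are bounded, or bounded by a fixed power of the degree. We expect the height restriction to be unnecessary, but our proof does not remove it. We have not optimized the exponent $1/100$ or computed $C$.

The polynomial $f$ is found at random, and only $O(\log n)$ random bits are used. Part of the argument gives the following statement about arbitrary polynomials with a few random monomials added.

\begin{thm}\label{thm:random}
For every $\eps>0$ there is an $r$ such that the following holds for all large $n$. Let $A\in\Z[x]$ be monic of degree $n$ with $A(0)=\pm1$, and let $f=A+x^{j_1}+\dots+x^{j_r}$, where the $j_i$ are independent and uniform in $\{1,\dots,n-1\}$. Then
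\[
\Pr(\disc(f)\text{ is a square})\le\eps.
\]
If moreover $\norm{A}_1\le\exp(n^{1/100})$, then
\[
\Pr(f\text{ is irreducible and }\Gal(f)\ne\Sym(n))\le\eps.
\]
\end{thm}

The first bound holds at any height. Since a polynomial with independent coefficients can be viewed as such a perturbation, the same estimates apply to the small box model.

\begin{cor}\label{cor:iid}
Let $R=x^n+\omega_{n-1}x^{n-1}+\dots+\omega_0$, where $\omega_0\ne0$ is a fixed integer and $\omega_1,\dots,\omega_{n-1}$ are independent with a fixed non-degenerate finitely supported law $\mu$ on $\Z$. Then $\Pr(\disc(R)\text{ is a square})\to0$. If $\omega_0=1$ and $\mu$ is uniform on $\{0,1\}$, then $\Pr(\Gal(R)=\Sym(n))\to1$.
\end{cor}

\subsection*{Related works}

In Tur\'an's problem, Eisenstein's criterion gives an irreducible polynomial at distance $O(n)$. Schinzel \cite{Sch70} showed that distance $3$ suffices if the degree is allowed to increase, and Banerjee and Filaseta \cite{BF} improved the bound on the new degree. With the degree fixed, small bounds have been verified by computer in low degrees \cite{BH,FM}. We know of no published bound independent of $n$, even for irreducibility alone and for $A$ with coefficients in $\{0,1\}$.

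For random polynomials with independent bounded coefficients, Breuillard and Varj\'u \cite{BV} proved irreducibility and containment of $\Alt(n)$ under the Riemann hypothesis for Dedekind zeta functions. Unconditional results for restricted classes of laws are due to Bary-Soroker and Kozma \cite{BK} and to Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}. Kogler \cite{Kog} recently proved the Odlyzko--Poonen conjecture on the irreducibility of random $0,1$ polynomials.

Our starting point is the work of Blachar, Breuillard and Kozma \cite{BBK}. They showed that the discriminant is a square with probability $O(1/\log n)$ when the R\'enyi entropy of order $2$ of $\mu$ exceeds $12$. Corollary~\ref{cor:iid} removes the entropy assumption, though without a rate of convergence.

For sparse polynomials, Kalogirou \cite{Kal} proved irreducibility with random exponents, building on work of Schinzel. Osada \cite{Osa} and Garmi \cite{Gar} determined the Galois groups of families of trinomials by studying inertia groups.

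\subsection*{Idea of the proof and structure of the paper}

There are three things to prove about $f$: that its Galois group contains a transposition, that the group is primitive if it is transitive, and that it is transitive.

As in \cite{BBK}, the transposition comes from a prime dividing the discriminant exactly once. The difficulty is to exclude double roots in large extensions of $\FF_p$. We use the fact that $xf'-jf$ does not involve the monomial $x^j$, and that modulo $p$ it depends only on the residue of $j$. So the possible double roots can be listed before $j$ is revealed. This is a variant of Poonen's decoupling of a polynomial from its derivative \cite{Poo}, and occupies \S\ref{sec:disc}.

In \S\ref{sec:repeated} we show that a single random monomial prevents a large repeated factor modulo all primes at once. The tool is an auxiliary polynomial, in the spirit of Stepanov's method and of Sudan's list decoding \cite{Sud}. As in \cite{Osa}, the Galois group is generated by inertia groups, so its blocks must be small. On the other hand, the Amoroso--David height bound \cite{AD} forces them to be large. This gives primitivity in \S\ref{sec:sym}.

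Factors of small degree are excluded in \S\ref{sec:small}, and the remaining factors in \S\ref{sec:large}. We arrange that a large fixed prime $p$ divides the constant term but not the linear one. The polynomials $B+x^{\lceil n/2\rceil}W$, with $W$ sparse and of low degree, then have $p$-adic roots which agree to $n/2$ digits. Suppose that many of them factor as $PQ$, with this root belonging to $Q$. For two such factorizations $\Res(Q,Q')$ is huge, while $\Res(P,Q')$ is essentially small. This contradicts the positivity of logarithmic energy. The argument is an elementary form of the arithmetic Hodge index theorem; arithmetic intersection theory was used for irreducibility in a different way by Charles \cite{Cha}. The proofs are assembled in \S\ref{sec:proof}.

\subsection*{Notations}

Throughout, $n$ is large. We call $B\in\Z[x]$ \textbf{moderate} if it is monic of degree $n$, $B(0)\ne0$, and $\norm{B}_1\le\exp(2n^{0.01})$. We write $\theta=x\frac{d}{dx}$, and $\overline B$ for the reduction of $B$ modulo the prime under discussion. The order of a nonzero element of a field is its multiplicative order, and $\ord_t(p)$ is the order of $p$ modulo $t$. For a finite set of primes $\PP$ we put $S(\PP)=\sum_{p\in\PP}1/p$.

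\section{Preliminaries}

\subsection{Heights}

Let $\Mah$ denote the Mahler measure. It is multiplicative, and $1\le\Mah(P)\le\norm{P}_1$ for nonzero $P\in\Z[x]$. An algebraic number $\alpha$ of degree $d$ has height $h(\alpha)=\frac1d\log\Mah(\alpha)$.

\begin{fact}\label{fact:heights}
The following hold with absolute implied constants.
\begin{enumerate}
\item (Dobrowolski \cite{Dob}.) If $\alpha\ne0$ has degree $d$ and is not a root of unity, then $\log\Mah(\alpha)\gg(\log 3d)^{-3}$.
\item (Liouville; see \cite[\S1.5]{BG}.) If $\alpha\ne\alpha'$ have degrees $d,d'$, then $|\alpha-\alpha'|\ge2^{-dd'}\Mah(\alpha)^{-d'}\Mah(\alpha')^{-d}$.
\item (Amoroso--David \cite[Th\'eor\`eme 1.6]{AD}.) There is an absolute $\kappa$ such that, if $\alpha_1,\alpha_2$ are multiplicatively independent and $D=[\Q(\alpha_1,\alpha_2):\Q]$, then $h(\alpha_1)h(\alpha_2)\gg D^{-1}(\log 3D)^{-\kappa}$.
\end{enumerate}
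\end{fact}

We also need Romanoff's theorem \cite{Rom}: for every prime $p$,
\begin{equation}\label{eq:romanoff}
\sum_{t\ge1,\ p\nmid t}\frac1{t\ord_t(p)}<\infty.
\end{equation}

\subsection{Random monomials}

A law on $\{1,\dots,n-1\}$ is \textbf{$(K,M)$-spread} if every point has mass at most $K/n$, and every residue class modulo $M$ has mass at least $1/(2M)$. It is then also $(K,M')$-spread for every $M'\mid M$. In particular, if a prime $q$ divides $M$, every class modulo $q$ has mass between $1/(2q)$ and $3/4$. The uniform law is $(2,M)$-spread for large $n$.

We fix $K\ge1$, and study
\begin{equation}\label{eq:model}
f=A+c(x^{j_1}+\dots+x^{j_r}),
\end{equation}
where $A\in\Z[x]$ is monic of degree $n$, $c\in\Z$, and the $j_i$ are independent with a common $(K,M)$-spread law. Note that $f$ is monic and $f(0)=A(0)$.

We write $\Pr(E)\le b+o^*(1)$ to mean the following. For every $\eps>0$ there are $M$ and $r_0$ such that, for each $r\ge r_0$, we have $\Pr(E)\le b+\eps$ for all sufficiently large $n$, uniformly in $A$, $c$ and the law. Finitely many such errors may be added, by taking a common multiple of the moduli $M$.

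\section{Prime divisors of the discriminant}\label{sec:disc}

No bound on the height is assumed in this section. We begin with multiple roots of large order.

\begin{lem}\label{lem:order}
Let $p$ be a prime with $p\mid M$ and $p\nmid c$, and let $T\ge1$. The probability that $f$ has a multiple root in $\overline{\FF}_p^{\times}$ of order greater than $T$ is at most
\[
\Big(\frac34\Big)^{r-1}+16K^2\sum_{t>T,\ p\nmid t}\frac1{t\ord_t(p)}+O_{K,p}\Big(\frac1{\log n}\Big).
\]
\end{lem}

\begin{proof}
Condition on the residues of all $j_i$ modulo $p$. They all coincide with probability at most $(3/4)^{r-1}$. Otherwise, choose two of the exponents, $u$ and $v$, with different residues, and condition on the values of all the others. Now $u$ and $v$ are independent, with atoms at most $2pK/n$. For $t$ prime to $p$, each of them lies in a given class modulo $t$ with probability at most
\begin{equation}\label{eq:class}
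\frac{2pK}n\Big(\frac n{pt}+1\Big)\le4K\max\Big\{\frac1t,\frac pn\Big\}.
\end{equation}

Write $f=B+cx^u+cx^v$. Every multiple root of $\overline f$ is a root of
\[
g=\theta\overline f-u\overline f=(\theta-u)\overline B+c(v-u)x^v\in\FF_p[x].
\]
This polynomial depends only on $v$, and the coefficient $c(v-u)$ is a fixed nonzero element of $\FF_p$. If $\beta$ has order $t$, then the equation $g(\beta)=0$ determines $v$ modulo $t$. Given $v$, the equation $\overline f(\beta)=0$ determines $u$ modulo $t$.

For $t\le n/p$, there are at most $t/\ord_t(p)$ Galois orbits of elements of order $t$. By \eqref{eq:class}, each consists of multiple roots with probability at most $(4K/t)^2$. This gives the second term.

For $t>n/p$, reveal $v$. We have $g\ne0$ except for at most one value of $v$. An element of order greater than $n/p$ has degree at least $\log(n/p)/\log p$, so a nonzero $g$ has $O_p(n/\log n)$ Galois orbits of such roots. Each consists of roots of $\overline f$ with probability at most $4Kp/n$. This gives the last term.
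\end{proof}

\begin{prop}\label{prop:disc}
Fix a finite set $\PP$ of primes greater than $100$. If no $p\in\PP$ divides $cA(0)$, then
\[
\Pr\big(v_p(\disc f)\ne1\text{ for all }p\in\PP\big)\le e^{-S(\PP)/2}+o^*(1).
\]
\end{prop}

\begin{proof}
Let $\eps>0$. By \eqref{eq:romanoff} and Lemma~\ref{lem:order}, we can fix $T\ge\max\PP$ so that the following holds when $M$ is divisible by all $p\in\PP$ and $r,n$ are large. Outside an event of probability $\eps/2$, there is no $p\in\PP$ for which $\overline f$ has a multiple root of order greater than $T$.

Consider the finite ring
\[
\mathcal R=\prod_{\mm}\Z[x]/\mm^3.
\]
Here $\mm=(p,\pi)$ ranges over the maximal ideals with $p\in\PP$ and $\pi\in\FF_p[x]$ monic irreducible, with nonzero roots of order at most $T$. The ring $\mathcal R$ is a quotient of $\Z[x]$, in which $x$ and $c$ are units. Take $M$ to be also a multiple of the order of $x$ in $\mathcal R$.

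The image of $f$ in $\mathcal R$ is a random walk with $r$ steps, each of which equals any given $cx^j$ with probability at least $1/(2M)$. The differences of these steps generate the additive group $(x-1)\mathcal R$. So for large $r$, the law of $f$ is within $\eps/2$ of the uniform law on a coset of $(x-1)\mathcal R$, in total variation and uniformly in all the data.

Under this uniform law the components of $f$ are independent. They are uniform when $\pi\ne x-1$, so $\pi^2\mid\overline f$ with probability $p^{-2\deg\pi}$. For $\pi=x-1$, the value $\overline f{}'(1)$ is uniform, so $\pi^2\mid\overline f$ with probability at most $1/p$.

Let $G_p$ be the event that, for some integer $2\le a<p$, the expansion $f=c_0+c_1(x-a)+c_2(x-a)^2+\cdots$ satisfies
\[
v_p(c_0)=1,\qquad p\mid c_1,\qquad p\nmid c_2,
\]
and $\pi^2\nmid\overline f$ for all the other $\pi$ under consideration. Under the uniform law these events are independent, and
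\[
\Pr(G_p)\ge\frac{p-2}{p^2}\Big(1-\frac1p\Big)^2\Big(1-\frac1p-\sum_{d\ge1}p^{-d}\Big)\ge\frac1{2p}.
\]
So none of them occurs with probability at most $e^{-S(\PP)/2}$.

Suppose that $G_p$ occurs and that $\overline f$ has no multiple root of order greater than $T$. Since $p\nmid f(0)$, the only multiple root of $\overline f$ is the double root $a$. By Hensel's lemma, $f=f_1f_2$ over $\Z_p$, where $f_1(x+a)$ is an Eisenstein quadratic, and $\disc(f_2)$ and $\Res(f_1,f_2)$ are units. Hence $v_p(\disc f)=v_p(\disc f_1)=1$.
\end{proof}

\section{Repeated factors of large degree}\label{sec:repeated}

For a prime $q$, say that a polynomial is \textbf{$q$-degenerate} if the exponents occurring in its reduction modulo $q$ are all congruent modulo $q$. The point of the next proposition is that its exceptional set does not depend on $q$.

\begin{prop}\label{prop:repeated}
Let $B$ be moderate, and put $f_j=B+x^j$. For all but $O(n^{0.92})$ values of $1\le j<n$, the following holds for every prime $q$. Either $f_j$ is $q$-degenerate, or the part of $\gcd(\overline{f_j},\overline{f_j}{}')\in\FF_q[x]$ prime to $x$ has degree less than $n^{0.97}$.
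\end{prop}

\begin{proof}
Write $g_{j,q}$ for this part of the gcd, and call $(j,q)$ \emph{bad} if both alternatives fail. We have
\begin{equation}\label{eq:cong}
B\equiv-x^j,\qquad\theta B\equiv jB\pmod{g_{j,q}}.
\end{equation}
In particular, $x$ and $B$ are invertible modulo $g_{j,q}$. Set
\[
m=n^{0.97},\qquad w=\lfloor n^{0.92}\rfloor,\qquad L=\lceil n^{0.04}\rceil,\qquad D=\lceil6n/L\rceil.
\]
Fix a window $\{u,\dots,u+w-1\}$ with $1\le u<n$. It suffices to show that $O(wn^{-0.08})$ of its elements belong to a bad pair.

\smallskip\emph{Small primes.}
Fix $q\le n^{1/4}$ and a residue class of $j$ modulo $q$. By \eqref{eq:cong}, $g_{j,q}$ divides $E=\theta\overline B-j\overline B$, which depends only on this class. If $E=0$, then $f_j$ is $q$-degenerate. So assume $E\ne0$.

For distinct $j,j'$ in the window, $\gcd(g_{j,q},g_{j',q})$ divides $x^{|j-j'|}-1$, and so has degree less than $w$. If the class contained $s=\lceil2n/m\rceil$ bad values, the least common multiple of the corresponding $g_{j,q}$ would have degree at least $sm-s^2w>n$. This is impossible, since it divides $E$. Thus all primes $q\le n^{1/4}$ together account for $O(n^{1/2}s)=O(n^{0.53})$ values of $j$.

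\smallskip\emph{An auxiliary polynomial.}
We look for a nonzero
\[
F(x,y,z)=\sum_{a<L}\sum_{i<D}c_{a,i}(z)x^iy^a,\qquad c_{a,i}\in\Z[z],\quad\deg c_{a,i}<L,
\]
such that
\begin{equation}\label{eq:aux}
F\Big(x,-\frac B{x^u},\frac{\theta B}B\Big)=0\quad\text{in }\Q(x).
\end{equation}
After multiplication by $x^{uL}B^L$, this is a system of at most $D+2nL\le3nL$ linear equations in $DL^2\ge6nL$ unknowns. Its coefficients are integers bounded by $(n\norm{B}_1)^{2L}$. By Siegel's lemma \cite[\S2.9]{BG}, there is a solution with coefficients of size $\exp(O(Ln^{0.01}))$.

The function $\theta B/B$ is not constant, as $B$ is not a monomial. So we may divide $F$ by the greatest common divisor of the $c_{a,i}$ in $\Z[z]$ without affecting \eqref{eq:aux}. By Gelfond's inequality, the bound on the coefficients is preserved. We therefore assume that this divisor is $1$.

Suppose that $(j,q)$ is bad, and write $j=u+e$ with $0\le e<w$. By \eqref{eq:cong} and \eqref{eq:aux}, $g_{j,q}$ divides $F(x,x^e,j)$ in $\FF_q[x]$. This polynomial has degree less than $D+Lw<m$. Hence
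\begin{equation}\label{eq:vanish}
\sum_{a<L}F_a(x,j)\,x^{ae}=0\quad\text{in }\FF_q[x],\qquad\text{where }F_a(x,z)=\sum_ic_{a,i}(z)x^i.
\end{equation}

\smallskip\emph{Orders of vanishing.}
For $k=\Q$ or $\FF_q$, let $I_a(k)$ be the set of $i$ for which $c_{a,i}$ is not in the $k$-span of $c_{a,0},\dots,c_{a,i-1}$. It has at most $L$ elements. If $F_a(x,j)\ne0$ in $\FF_q[x]$, then its order of vanishing at $x=0$ lies in $I_a(\FF_q)$.

In \eqref{eq:vanish}, either all terms vanish, or two nonzero terms have the same order at $0$. So either $j$ is a common zero of the $c_{a,i}$ modulo $q$, or $e$ belongs to
\[
\mathcal E(\FF_q),\qquad\text{where }\mathcal E(k)=\Big\{\frac{i'-i}{a-a'}:a\ne a',\ i\in I_a(k),\ i'\in I_{a'}(k)\Big\}.
\]
Note that $|\mathcal E(k)|\le L^4$.

For each $a$, choose a nonzero maximal minor $\Delta_a$ of the coefficient matrix of $(c_{a,i})_{i\in I_a(\Q)}$. If $q\nmid\Delta_a$, then $I_a(\FF_q)=I_a(\Q)$. Next, the $c_{a,i}$ have no common complex zero, so $1$ lies in the $\Q$-span of the polynomials $z^bc_{a,i}$ with $b<L$. By Cramer's rule, their $\Z$-span contains a nonzero integer $\Delta'$ which is a minor of size at most $2L$ of their coefficient matrix. Put $\Delta=\Delta'\prod_a\Delta_a$. Then
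\[
\log|\Delta|\ll L^3n^{0.01}\ll n^{0.13}.
\]

If $q\nmid\Delta$, the $c_{a,i}$ have no common zero modulo $q$, and $\mathcal E(\FF_q)=\mathcal E(\Q)$. So all these primes together account for at most $L^4$ values of $j$.

There remain $O(n^{0.13})$ primes $q\mid\Delta$ with $q>n^{1/4}$. For each of them, some $c_{a,i}$ is nonzero modulo $q$ and so has fewer than $L$ roots. Thus $q$ accounts for at most $L^4+L(w/q+1)$ values of $j$. The total is
\[
O\big(n^{0.13}(n^{0.16}+wn^{-0.21})\big)=O(wn^{-0.08}).\qedhere
\]
\end{proof}

\section{From a transposition to the symmetric group}\label{sec:sym}

We first give a deterministic criterion.

\begin{prop}\label{prop:criterion}
Let $f=\sum b_ix^i$ be moderate and irreducible, with $n$ large. Suppose that:
\begin{enumerate}
\item $v_p(\disc f)=1$ for some prime $p\ge5$ not dividing $f(0)$;
\item $\deg\gcd(\overline f,\overline f{}')\le2n^{0.97}$ modulo every prime;
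\item $|b_i|\ne|b_{n-i}|$ for some $i$.
\end{enumerate}
Then $\Gal(f)=\Sym(n)$.
\end{prop}

\begin{proof}
Let $G=\Gal(f)$. A root moved by an element of an inertia group reduces to a multiple root of $\overline f$. So by (2),
\begin{equation}\label{eq:support}
\text{every element of an inertia group moves at most $4n^{0.97}$ roots.}
\end{equation}

By (1), the inertia group at a prime $\mathfrak p$ above $p$ is generated by a transposition $\tau=(\alpha_1\,\alpha_2)$. The ratio $\alpha_1/\alpha_2$ is congruent to $1$ modulo $\mathfrak p$. If it were a root of unity, its order would be a nontrivial power of $p$, and the ramification index of $\mathfrak p$ would be at least $p-1>2$. So it is not a root of unity.

Call two roots equivalent if they are equal or if the transposition exchanging them lies in $G$. This is an equivalence relation, and $G$ permutes its classes transitively. Let $m$ be their common size. If $m=n$ we are done, so suppose that $m<n$.

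By Minkowski's theorem, $G$ is generated by inertia groups. Some element of an inertia group therefore moves a class, and \eqref{eq:support} gives $m\le4n^{0.97}$. The stabilizer of $\alpha_1$ preserves its class, so
\[
[\Q(\alpha_1,\alpha_2):\Q]\le nm\le4n^{1.97},\qquad\text{while}\qquad h(\alpha_1)h(\alpha_2)\le4n^{-1.98}.
\]
By Fact~\ref{fact:heights}(3), there is a relation $\alpha_1^a\alpha_2^b=1$ with $(a,b)\ne(0,0)$. Applying $\tau$ and dividing gives $(\alpha_1/\alpha_2)^{a-b}=1$. Hence $a=b$, and $\zeta=\alpha_1\alpha_2$ is a root of unity.

Suppose that $\zeta\notin\Q$. Some element $\sigma$ of an inertia group acts nontrivially on $\Q(\zeta)$, and so moves every conjugate of $\zeta$. For each $\gamma\in G$, it therefore moves $\gamma\alpha_1$ or $\gamma\alpha_2$. Averaging over $\gamma$ shows that $\sigma$ moves at least $n/2$ roots, contrary to \eqref{eq:support}.

Thus $\alpha_2=\pm1/\alpha_1$. By irreducibility, $x^nf(\pm1/x)=\pm f(x)$, which contradicts (3).
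\end{proof}

We return to the random polynomial \eqref{eq:model}.

\begin{prop}\label{prop:sym}
Let $\PP$ be as in Proposition~\ref{prop:disc}, and let $c=1$. Suppose that $\norm{A}_1\le2\exp(n^{0.01})$, that $A(0)$ is nonzero and has no prime factor in $\PP$, and that the coefficients of $1,x,\dots,x^{\lfloor\sqrt n\rfloor}$ in $A$ have no common prime factor. Then
\[
\Pr(f\text{ is irreducible and }\Gal(f)\ne\Sym(n))\le e^{-S(\PP)/2}+o^*(1).
\]
\end{prop}

\begin{proof}
We check the conditions of Proposition~\ref{prop:criterion}. Condition (1) is given by Proposition~\ref{prop:disc}. Write $f=B+x^{j_r}$, and note that $B$ and $f$ are moderate for large $n$.

Given $B$, condition (3) fails for at most two values of $j_r$. Indeed, if $B$ satisfies (3) at some $i$, then failure requires $j_r\in\{i,n-i\}$. If it does not, failure requires $j_r=n/2$, because $|b+1|\ne|b|$ for every integer $b$.

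We turn to (2). With probability $1-O(rK/\sqrt n)$, all $j_i$ exceed $\sqrt n$. Then $\overline f$ vanishes at $0$ to order at most $\sqrt n$ modulo every prime. By Proposition~\ref{prop:repeated}, applied conditionally on $B$, it remains to bound the probability that $f$ is $q$-degenerate for some $q$.

In that case, all exponents occurring in $\overline f$ are congruent to $n$ modulo $q$. So $q\mid nA(0)$, which leaves $O(n^{0.01})$ primes. Fix one of them. Given the other exponents, at most one value $j_i\not\equiv n\pmod q$ makes $f$ $q$-degenerate. So the probability for this $q$ is at most
\[
\Pr(j_1\equiv n\bmod q)^r+rK/n.
\]
Take $M$ divisible by all primes $q\le4K$. Then $\Pr(j_1\equiv n\bmod q)$ is at most $3/4$ for these primes, and at most $2K/\min\{q,n\}$ for the others. The sum over $q$ is $o^*(1)$.
\end{proof}

\section{Factors of small degree}\label{sec:small}

\begin{lem}\label{lem:nontorsion}
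Let $B$ be moderate. There are $O(n^{0.9})$ values of $1\le j<n$ for which $B+x^j$ has a root of degree at most $n^{0.1}$ that is not a root of unity.
\end{lem}

\begin{proof}
We may assume that $j\le n-n^{0.9}$. Put $\delta=n^{-0.2}$ and $\phi(z)=z^nB(1/z)$. The root in question is a nonzero algebraic integer. By Fact~\ref{fact:heights}(1), it has a conjugate whose inverse $\beta$ satisfies $|\beta|\le1-2\delta$. Since $\phi(\beta)=-\beta^{n-j}$,
\begin{equation}\label{eq:tiny}
\log|\phi(\beta)|\le-n^{0.7}.
\end{equation}

Let $a$ range over the zeros of $\phi$ in the open unit disc, with multiplicity. We have $\sum_a(1-|a|)\le\log\Mah(B)\ll n^{0.01}$. So the multiset $Z$ of zeros with $|a|\le1-\delta$ has size $O(n^{0.21})$. The Poisson--Jensen formula reads
\[
\log|\phi(\beta)|=\sum_a\log\Big|\frac{\beta-a}{1-\bar a\beta}\Big|+\int_{|z|=1}\frac{1-|\beta|^2}{|z-\beta|^2}\log|\phi(z)|\,\frac{|dz|}{2\pi}.
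\]
The kernel is at most $1/\delta$. As $\log|\phi|$ has nonnegative mean and is at most $2n^{0.01}$ on the circle, its negative part has mean at most $2n^{0.01}$. So the integral is at least $-O(n^{0.21})$.

For $a\notin Z$, put $t=(1-|a|)/(1-|\beta|)\le\frac12$. The corresponding term is at least $\log\frac{1-t}{1+t}\ge-3t$. So these terms also sum to at least $-O(n^{0.21})$. A term with $a\in Z$ is at least $\log(|\beta-a|/2)$. Comparing with \eqref{eq:tiny}, we find $a\in Z$ with $|\beta-a|\le\exp(-n^{0.4})$.

Each such $\beta$ has degree at most $n^{0.1}$ and Mahler measure at most $\norm{B}_1+1$. By Fact~\ref{fact:heights}(2), two different ones are at distance at least $\exp(-O(n^{0.2}))$. So there are at most $|Z|$ possible values of $\beta$. Each determines $j$, through $\phi(\beta)=-\beta^{n-j}$.
\end{proof}

\begin{prop}\label{prop:small}
Suppose that $c=1$, $A(0)\ne0$ and $\norm{A}_1\le2\exp(n^{0.01})$. The probability that $f$ has an irreducible factor other than $x-1$ of degree at most $n^{0.1}$ is $o^*(1)$.
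\end{prop}

\begin{proof}
By Lemma~\ref{lem:nontorsion}, applied to $j_r$, it suffices to consider cyclotomic factors. For large $n$, these have a root $\zeta$ of order $2\le t\le n$.

Each $\zeta^{j_i}$ has atoms at most $2K/t$. A nonzero complex number is a sum of two numbers of modulus $1$ in at most two ordered ways. Hence $\zeta^{j_1}+\zeta^{j_2}$ takes a given nonzero value with probability at most $2(2K/t)^2$, and the value $0$ with probability at most $2K/t$. Conditioning on $j_3$ shows that $\zeta^{j_1}+\zeta^{j_2}+\zeta^{j_3}$ has atoms at most $3(2K/t)^2$. So the orders $t>T$ contribute $O(K^2/T)$.

For $2\le t\le T$, take $M$ divisible by $t$. Then each $\zeta^{j_i}$ takes each of the values $1$ and $\zeta$ with probability at least $1/(2t)$. By the Kolmogorov--Rogozin inequality, $\Pr(f(\zeta)=0)=O_t(r^{-1/2})$. Choosing first $T$ and then $r$ large proves the proposition.
\end{proof}

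\section{Factors of large degree}\label{sec:large}

Put $\ell=\lceil n/2\rceil$ and $w=\lfloor n^{0.05}\rfloor$. Let $\WW$ be the set of sums of $100$ distinct monomials $x^i$ with $0\le i<w$, so that $|\WW|\gg n^5$.

\begin{prop}\label{prop:large}
Let $B$ be moderate, and let $p>10^{12}$ be a prime with $p\mid B(0)$ and $p\nmid B'(0)$. There are $O(n^{4.2})$ polynomials $W\in\WW$ for which
\[
f_W=B+x^\ell W
\]
is reducible but has no irreducible factor of degree at most $n^{0.1}$.
\end{prop}

\begin{proof}
For each prime $q$, fix a valuation $\nu_q$ on $\overline\Q$ above $q$, normalized by $\nu_q(q)=\log q$. All roots of $f_W$ are algebraic integers. Modulo $p$, the polynomial $f_W$ has a simple root at $0$. So it has exactly one root $\xi_W$ with $\nu_p(\xi_W)>0$. By Hensel's lemma this root lies in $\Z_p$, whence $\nu_p(\xi_W)\ge\log p$.

For each $W$ to be counted, write $f_W=P_WQ_W$ with $P_W,Q_W$ monic and nonconstant, and $Q_W(\xi_W)=0$. Fix $d_1>n^{0.1}$, put $d_2=n-d_1$, and consider only those $W$ with $\deg P_W=d_1$. Let $N$ be their number. It suffices to show that $N\ll n^{3.2}$.

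For $W\ne W'$, a common root of $f_W$ and $f_{W'}$ would be a root of $W-W'$, and so would have degree less than $w$. There is no such root, so $\Res(f_W,f_{W'})$ is a nonzero integer. All roots have modulus at most $H=\exp(3n^{0.01})$, which also bounds $\Mah(f_W)$. With $\Lambda=n^{2.1}$, it follows that any roots $\alpha$ of $f_W$ and $\alpha'$ of $f_{W'}$ satisfy
\begin{equation}\label{eq:sep}
|\alpha-\alpha'|\ge2e^{-\Lambda},\qquad0\le\nu_q(\alpha-\alpha')\le\Lambda\quad\text{for all }q.
\end{equation}

Define a signed measure, of total mass $0$ and total variation at most $2$, by
\[
u_W=\frac1{d_1}\sum_{P_W(\alpha)=0}\delta_\alpha-\frac1{d_2}\sum_{Q_W(\alpha)=0}\delta_\alpha,
\]
with roots counted with multiplicity. For $W\ne W'$, put
\[
X(W,W')=\iint\log|z-z'|\,du_W(z)\,du_{W'}(z').
\]
This is a linear combination of the logarithms of the absolute values of four nonzero integers, namely the resultants of $P_W$ or $Q_W$ with $P_{W'}$ or $Q_{W'}$. Factoring these integers gives
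\begin{equation}\label{eq:product}
X(W,W')=\sum_q\iint\nu_q(z-z')\,du_W(z)\,du_{W'}(z').
\end{equation}
We bound $\sum_{W\ne W'}X(W,W')$ from above using the definition, and from below using \eqref{eq:product}.

\smallskip\emph{The upper bound.}
Replace each point mass by the uniform probability measure on the circle of radius $e^{-\Lambda}$ around it. By \eqref{eq:sep} and the mean value property, this does not change $X(W,W')$ for $W\ne W'$. The mean of $\log|z-z'|$ over any two of the circles lies in $[-\Lambda,\Lambda]$. So each diagonal term now has absolute value at most $4\Lambda$.

A compactly supported signed measure $U$ of total mass zero, whose total variation measure has finite energy, satisfies $\iint\log|z-z'|\,dU\,dU\le0$; see \cite[Lemma I.1.8]{ST}. Applying this to the sum of the $N$ smoothed measures gives
\begin{equation}\label{eq:upper}
\sum_{W\ne W'}X(W,W')\le4N\Lambda.
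\end{equation}

\smallskip\emph{Pairs of units.}
Write the $q$-th term of \eqref{eq:product} as $X_q^0+X_q^1$. Here $X_q^0$ comes from pairs with $\nu_q(z),\nu_q(z')>0$, and $X_q^1$ from pairs with $\nu_q(z)=\nu_q(z')=0$. The other pairs contribute nothing.

The negative terms of $X_q^1$ pair a root of $P_W$ with a root of $Q_{W'}$, or a root of $P_{W'}$ with a root of $Q_W$. If $\alpha$ is a root of $P_W$ with $\nu_q(\alpha)=0$, then
\[
\sum_{Q_{W'}(\alpha')=0}\nu_q(\alpha-\alpha')\le\nu_q(f_{W'}(\alpha))=\nu_q\big((W'-W)(\alpha)\big).
\]
Summing over $\alpha$ and $q$, we get at most
\[
\log|\Res(P_W,W'-W)|\le d_1\log200+w\log H\le d_1(\log200+1).
\]
The same holds with $W$ and $W'$ exchanged. Therefore
\begin{equation}\label{eq:units}
\sum_qX_q^1(W,W')\ge-\frac{2(\log200+1)}{d_2}.
\end{equation}

\smallskip\emph{The prime $p$.}
The only pair contributing to $X_p^0$ is $(\xi_W,\xi_{W'})$, with weight $1/d_2^2$. All the other roots of $f_{W'}$ are $\nu_p$-units, so
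\[
\nu_p(\xi_W-\xi_{W'})=\nu_p(f_{W'}(\xi_W))=\nu_p\big(\xi_W^\ell(W'-W)(\xi_W)\big)\ge\ell\log p.
\]
Since $\ell\ge d_2/2$, this gives
\begin{equation}\label{eq:gain}
X_p^0(W,W')\ge\frac{\log p}{2d_2}.
\end{equation}

\smallskip\emph{The other primes.}
The term $X_q^0$ vanishes unless $q\mid B(0)$. For $t>0$, the relation $\nu_q(z-z')>t$ partitions $\{z:\nu_q(z)>0\}$ into discs $\mathcal D$. By \eqref{eq:sep},
\[
X_q^0(W,W')=\int_0^\Lambda\sum_{\mathcal D}u_W(\mathcal D)\,u_{W'}(\mathcal D)\,dt.
\]
Summed over all pairs $(W,W')$, including the diagonal, the integrand is a sum of squares. Each diagonal term is at most $4$. Hence
\begin{equation}\label{eq:others}
\sum_{W\ne W'}X_q^0(W,W')\ge-4N\Lambda.
\end{equation}

Finally, $B(0)$ has at most $3n^{0.01}$ prime factors, and $\frac12\log p-2(\log200+1)\ge1$. Combining \eqref{eq:product}--\eqref{eq:others}, we obtain
\[
\frac{N(N-1)}{d_2}\le4N\Lambda(1+3n^{0.01}).
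\]
So $N\ll n^{3.11}$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only finitely many $A$ of bounded degree satisfy the hypothesis, and every $\Sym(n)$ is the Galois group of a monic integer polynomial of degree $n$. So we may assume that $n$ is large.

Fix a prime $p_0>10^{12}$, and a finite set $\PP$ of primes greater than $p_0$ with $e^{-S(\PP)/2}\le\frac14$. We make three deterministic changes to $A$.
\begin{enumerate}
\item Change the constant term by at most $p_0\prod_{p\in\PP}p$, so that it is $0$ modulo $p_0$ and $1$ modulo every $p\in\PP$. In particular it is nonzero.
\item Change the coefficient of $x$ by at most $1$, so that it is not divisible by $p_0$.
\item Add a monomial $x^{j_0}$ with $2\le j_0\le\sqrt n$, so that the coefficients of $1,x,\dots,x^{\lfloor\sqrt n\rfloor}$ have no common prime factor. This is possible, since each of the $O(n^{0.01})$ primes dividing the constant term excludes at most one value of $j_0$.
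\end{enumerate}
Call the result $A_1$, and consider
\[
f=A_1+x^\ell W+x^{j_1}+\dots+x^{j_r}.
\]
Here $W$ is uniform in $\WW$, the $j_i$ are uniform in $\{1,\dots,n-1\}$, and all of these are independent.

Take $r_0$ so that, for $K=2$ and $r\ge r_0$, the two errors $o^*(1)$ in Propositions~\ref{prop:sym} and~\ref{prop:small} sum to at most $\frac14$ for large $n$. This $r_0$ is an absolute constant. Choose $r\in\{r_0,r_0+1\}$ so that $f(1)=A_1(1)+100+r$ is nonzero. Then $\norm{f-A}_1$ is bounded by an absolute constant.

First condition on $W$. The polynomial $A_1+x^\ell W$ satisfies the hypotheses of both propositions. So with probability at least $\frac12$, both of the following hold:
\begin{itemize}
\item $f$ has no irreducible factor of degree at most $n^{0.1}$;
\item $f$ is reducible or has Galois group $\Sym(n)$.
\end{itemize}

Now condition instead on $j_1,\dots,j_r$. With probability $1-o(1)$ none of them equals $1$. In that case Proposition~\ref{prop:large} applies to $B=A_1+\sum_ix^{j_i}$ and the prime $p_0$. So the probability that $f$ is reducible, but has no irreducible factor of degree at most $n^{0.1}$, is $O(n^{4.2}/|\WW|)+o(1)=o(1)$.

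Therefore $f$ is irreducible with Galois group $\Sym(n)$ with probability at least $\frac12-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Choose a finite set $\PP$ of primes greater than $100$ with $e^{-S(\PP)/2}\le\eps/2$, and apply Propositions~\ref{prop:disc} and~\ref{prop:sym} with $K=2$. An integer divisible by a prime exactly once is not a square.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
Let $b$ and $b+c$ be distinct atoms of $\mu$, and put $K=2/\mu(b)$. Fix $r$ and $M$, and condition on the multiset $\{\omega_1,\dots,\omega_{n-1}\}$. With probability $1-o(1)$, it contains $b$ at least $n/K$ times and $b+c$ at least $r$ times.

Replace $r$ uniformly chosen occurrences of $b+c$ among these coefficients by $b$, and call the resulting polynomial $A$. Let $J$ be the set of $1\le j<n$ for which $x^j$ has coefficient $b$ in $A$. Then $J$ is a uniformly random set of its size. By Chebyshev's inequality, the uniform law on $J$ is $(K,M)$-spread with probability $1-o(1)$.

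Given $A$, the replaced positions form a uniform $r$-element subset of $J$. So the conditional law of $R$ is within $O(r^2K/n)$, in total variation, of the law \eqref{eq:model}.

The first claim now follows from Proposition~\ref{prop:disc}, with $\PP$ avoiding the divisors of $c\,\omega_0$ and $S(\PP)$ arbitrarily large. For the second, take $b=0$ and $c=1$. Proposition~\ref{prop:sym} shows that, with probability tending to $1$, $R$ is reducible or has Galois group $\Sym(n)$. By \cite[Theorem 1.1]{Kog}, it is irreducible with probability tending to $1$.
\end{proof}

\end{document}
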